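\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAp}{Theorem A$'$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}\ }
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
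\newcommand{\fn}{\mathfrak n}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CU}{\mathcal U}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\rhoch}{\check\rho}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Opgen}{\operatorname{Op}^{\mathrm{gen}}}
\newcommand{\Opbargen}{\overline{\operatorname{Op}}{}^{\mathrm{gen}}}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\GMaps}{GMaps}
\DeclareMathOperator{\Dmod}{D-mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title{The homotopy type of the space of generic opers}
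\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group and $\sigma$ any meromorphic $G$-connection on a smooth projective complex curve. We prove that the space of generic oper structures on $\sigma$, as well as that of generic extended oper structures, has the homotopy type of a point. Over any algebraically closed field of characteristic zero, we deduce that the map from generic opers to $G$-local systems is universally homologically contractible and has $\CO$-contractible fibers.
\end{abstract}

\maketitle

\section{Introduction}

Beraldo, Kazhdan and Schlank \cite{BKS} showed that the space of generic \emph{extended} oper structures on a local system for a \emph{classical} group has the \emph{de Rham homology} of a point. We remove these three restrictions at once. Theorem A treats genuine opers as well as extended ones, holds for every reductive group, and determines the whole homotopy type. The connection may be reducible and may have arbitrary singularities. Theorems B and C give the consequences for D-modules and for coherent cohomology.

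\ssec{The first main theorem}

\sssec{}
Fix an algebraically closed field $k$ of characteristic zero, a smooth connected projective curve $X$ with function field $K$, and a connected reductive group $G$ with a Borel subgroup $B$. Let $\fg^{\geq -1}\subseteq\fg$ be the sum of $\fb$ and the negative simple root spaces.

A \emph{meromorphic $G$-connection} $\sigma$ is a $G$-bundle with connection on a nonempty open subset of $X$. A $B$-reduction is an \emph{extended oper structure} if, in trivializations compatible with it, the connection form takes values in $\fg^{\geq -1}$. It is a (genuine) \emph{oper structure} if, in addition, the negative simple root components of this form are invertible. The generically defined structures of these two kinds form prestacks
$$
\Opgen_{G,\sigma}\subseteq\Opbargen_{G,\sigma}.
$$
When $k=\bbC$, every prestack $\CY$ has a homotopy type $|\CY|$, and we call $\CY$ \emph{contractible} if $|\CY|$ is a point. The definitions are recalled in Section \ref{sec:prelim}.

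\begin{thmA}
Let $k=\bbC$. For every connected reductive group $G$ and every meromorphic $G$-connection $\sigma$ on $X$, both $\Opgen_{G,\sigma}$ and $\Opbargen_{G,\sigma}$ are contractible.
\end{thmA}

In particular, both spaces are nonempty and simply connected, and their reduced integral homology vanishes.

\sssec{}
We will prove a more general statement. Let $\fh\subseteq\fg$ be any $B$-stable subspace containing $\fg^{\geq-1}$. Call a $B$-reduction an \emph{$\fh$-flag} if the connection form takes values in $\fh$. The $\ell$-jets of $\fh$-flags form a smooth irreducible variety $J^\ell$.

\begin{thmAp}
Let $k=\bbC$ and let $\CU\subseteq J^\ell$ be any nonempty Zariski open subset. The space $\CZ_\sigma(\CU)$ of generic $\fh$-flags on $\sigma$ whose $\ell$-jet generically lies in $\CU$ is contractible.
\end{thmAp}

For $\fh=\fg^{\geq -1}$, extended opers correspond to $\CU=J^0$ and genuine opers to an open subset of $J^1$. So Theorem A is a special case.

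\begin{rem}
The hypothesis on $\fh$ cannot be weakened. A $B$-stable subspace $\fh\supseteq\fb$ that does not contain $\fg^{\geq-1}$ lies in a proper parabolic subalgebra, and then an irreducible $\sigma$ has no $\fh$-flags.
\end{rem}

\ssec{Earlier work}

\sssec{}
On the punctured disc, oper structures exist by \cite{FZ}. On a curve, Arinkin \cite{Ar} proved that $\Opbargen_{G,\sigma}$ is nonempty, and left open the same question for $\Opgen_{G,\sigma}$ with $\sigma$ reducible. See \cite{Ka} for a difference analogue of his theorem.

The main theorem of \cite{BKS} is the homological contractibility of $\Opbargen_{G,\sigma}$, for $G$ classical and $\sigma$ without singularities. For general $G$, homological contractibility for \emph{irreducible} $\sigma$ without singularities is equivalent to the geometric Langlands conjecture by \cite{GLC4}, and so it follows from \cite{GLC5}. The latter paper raises the question of finding a direct proof. Our proof of Theorem A uses none of these results.

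\sssec{}
Several ideas are borrowed. The linear model of Section \ref{ssec:model} is a variant of those in \cite{Ga, Ba, BKS}. Combining deformation theory with properness is the strategy of \cite{Ar}, and comparing the numbers of equations and of unknowns is that of \cite{BKS}. In differential topology, the role of flags with an invertible linearization goes back to Gromov \cite{Gr}, and singular horizontal germs are known to have infinite codimension \cite{PS}. Our way of cancelling residues is akin to the period corrections used for holomorphic Legendrian curves in \cite{FL}. For recent homotopical results on spaces of curves with no differential constraint, see \cite{Be}.

\ssec{The second main theorem}

\sssec{}
Let $k$ be arbitrary again. Denote by $\LS_G$ the stack of $G$-local systems on $X$, and by $\pi:\Opgen_G\to\LS_G$ the prestack of local systems equipped with a generic oper structure. For $G$ classical, \cite{BKS} identifies $\pi_{*,\dR}(\omega)$ with the Steinberg D-module and leaves $\pi_!(\omega)$ undetermined. The difficulty is that $\pi$ is not pseudo-proper.

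\begin{thmB}
For every connected reductive $G$, the functor $\pi^!:\Dmod(\LS_G)\to\Dmod(\Opgen_G)$ is fully faithful, and it remains so after any base change. In particular,
$$
\pi_!(\omega_{\Opgen_G})\simeq\omega_{\LS_G}.
$$
The same holds for extended opers.
\end{thmB}

\sssec{}
Together with a computation from \cite{BKS}, this yields the following.

\begin{thmC}
For every $G$ and every meromorphic $\sigma$, we have $H^*(\Opgen_{G,\sigma},\CO)\simeq k$.
\end{thmC}

We make no claim about the coherent cohomology of $\Opbargen_{G,\sigma}$.

\ssec{Outline of the proofs}

\sssec{}
First we show that the choice of $\CU$ is irrelevant. A Hecke modification at one point of $X$ places any family of $\fh$-flags in a larger family, which is cut out of a smooth one by $c$ equations. As the modification grows, $c$ stays bounded, while the flags whose jets avoid $\CU$ satisfy more and more independent conditions. By Morse theory, discarding these flags does not change the homotopy type. This already settles the case of the trivial connection, because the flags in the big cell are contracted by $\rhoch$.

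\sssec{}
Next we deform $\sigma$. An arbitrary deformation meets local obstructions at the singular points. We only treat \emph{mild} deformations, which preserve the formal type of the existing singularities and create simple poles with nilpotent residues. Along these, families of $\fh$-flags can be deformed with bounded degree. It follows that the theorem holds for a very general connection.

\sssec{}
Finally, an arbitrary deformation of $\sigma$ is a limit of mild ones: it suffices to let the new poles move into the old singularities. A connectedness argument then shows that any sphere of $\fh$-flags on $\sigma$ can be moved to a very general connection, where it is null-homotopic. Properness carries the null-homotopy back to $\sigma$.

\ssec{Structure of the paper}
Section \ref{sec:prelim} sets up the notation and Section \ref{sec:models} constructs the local models. In Section \ref{sec:reduction}, we eliminate $\CU$ and deduce Theorem B from Theorem A$'$. Section \ref{sec:mild} deals with mild deformations. Theorems A$'$ and C are proved in Sections \ref{sec:main} and \ref{sec:O}.

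\section{Notation and preliminaries}\label{sec:prelim}

\ssec{Prestacks and generic maps}

\sssec{}
Schemes are classical and of finite type over $k$. A prestack is a presheaf of spaces on affine schemes. For $k=\bbC$, the homotopy type of a prestack is the homotopy colimit
$$
|\CY|:=\colim_{S\to\CY}S(\bbC),
$$
where $S(\bbC)$ has the analytic topology. A map of spaces is \emph{$n$-connected} if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$.

\sssec{}
An open subset $U\subseteq X\times S$ is a \emph{domain} if it surjects onto $S$. An $S$-point of $\GMaps(X,Y)$ is a map to $Y$ defined on a domain, up to shrinking the domain. We write $K_S$ for the ring $\GMaps(X,\bbA^1)(S)$.

\ssec{Flags}

\sssec{}
All our spaces depend only on the adjoint group, so we assume that $G$ is adjoint and nontrivial. Fix a maximal torus of $B$, and let $N^-$ be the opposite maximal unipotent subgroup. The cocharacter $\rhoch$ acts on $\fg^{-\alpha}$ with weight $-\hgt\alpha$. Fix $\fh$ as in Theorem A$'$ and put $r=\dim\fh/\fb$. Let $V$ be the irreducible representation of highest weight $2\rho$, so that $G/B\subseteq\bbP V$.

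\sssec{}\label{sssec:families}
A \emph{family of connections} over a scheme $T$ is a $T$-relative connection $\nabla=d+A$ on the trivial $G$-bundle over a domain $U\subseteq X\times T$. Nothing is lost by trivializing the bundle: a $G$-bundle on $X\times T$ is trivial on a domain, \'etale locally on $T$, by \cite{DS}.

A flag $f=gB$ is an $\fh$-flag if the connection form of
$$
g^{-1}\nabla g=d+g^{-1}dg+\Ad(g^{-1})A
$$
is $\fh$-valued. We call $g$ a \emph{frame} of $f$, and set $\fb_f=\Ad(g)\fb$ and $\fh_f=\Ad(g)\fh$. An $S$-family of generic flags has a frame $g\in G(K_S)$ Zariski locally on $S$. The generic $\fh$-flags form a closed subfunctor
$$
\CZ\subseteq T\times\GMaps(X,G/B).
$$
For a single connection $\sigma$, we write $\CZ_\sigma$.

\sssec{}\label{sssec:gauge}
Suppose that $f$ is an $\fh$-flag for $\nabla'$ and that $h^{-1}\nabla''h-\nabla'$ is $\fh_f$-valued. Then $hf$ is an $\fh$-flag for $\nabla''$. The linearization of the $\fh$-flag condition at a $k$-point $f$ of $\CZ$ is the differential operator
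$$
L_f:\fg_K/\fb_f\longrightarrow(\fg_K/\fh_f)\otimes\Omega_K,\qquad u\mapsto\nabla u.
$$
We fix a nonzero derivation $\partial$ of $K$ over $k$. Recall that $K[\partial]$ is left and right Euclidean, so that any matrix over it can be diagonalized by invertible row and column operations.

\ssec{Jets}

\sssec{}
Put $J^0=U\times G/B$. Let $\CD^0\subseteq T_{J^0/T}$ be spanned by the $\nabla$-horizontal direction and by the $G$-invariant distribution $\fh/\fb$ on $G/B$. The $\fh$-flags are the sections of $J^0\to U$ tangent to $\CD^0$.

Inductively, $J^{\ell+1}\to J^\ell$ is the affine bundle of lines in $\CD^\ell$ that project isomorphically to $T_X$, and $\CD^{\ell+1}$ is the preimage of the tautological line. An $\fh$-flag $f$ lifts to a section $j^\ell f$ of $J^\ell$ tangent to $\CD^\ell$.

For $\CU\subseteq J^\ell$ open, let $\CZ(\CU)\subseteq\CZ$ be the open subfunctor of those $f$ such that $j^\ell f$ maps some domain into $\CU$. \emph{We always assume that $\CU$ surjects onto $T$.}

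\sssec{}\label{sssec:bracket}
The iterated brackets of $\CD^\ell$ span $T_{J^\ell/T}$. For $\ell=0$, this holds because $\fh$ generates $\fg$. Suppose that $\CD^\ell$ has a local basis $\nu,\nu_1,\dots,\nu_r$, with the $\nu_i$ vertical over $U$. Then $\CD^{\ell+1}$ is spanned by $\nu+\sum\phi_i\nu_i$ and the $\partial/\partial\phi_i$, where the $\phi_i$ are fiber coordinates. One bracket recovers the $\nu_i$, and the claim follows by induction.

\ssec{A linear model}\label{ssec:model}

\sssec{}
For a finite-dimensional $k$-subspace $E\subseteq K$, let
$$
Y_E\subseteq T\times\big((V\otimes E)\setminus 0\big)
$$
be the closed subscheme of pairs $(t,v)$ such that $[v]$ is a generic $\fh$-flag for $\nabla_t$. Let $R$ be either $K$ or the ring of functions on a nonempty affine open subset of $X$, and put $Y_R=\colim_{E\subseteq R}Y_E$. We denote by $Y_E(\CU)$ and $Y_R(\CU)$ the preimages of $\CZ(\CU)$.

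\begin{lem}\label{lem:model}
Let $\bH$ be a colimit-preserving functor on prestacks over $T$ that inverts Zariski-local equivalences and the projections $\CY\times\bbA^1\to\CY$. Then $\bH(Y_R(\CU))\to\bH(\CZ(\CU))$ is an isomorphism.
\end{lem}

\begin{proof}
The case $R=K$ follows from the others by a filtered colimit, so let $R$ have countable dimension. Colimits of prestacks commute with base change. Hence it suffices to prove that $\bH$ inverts $S\times_\CZ Y_R\to S$ for each affine $S\to\CZ$.

Localizing on $S$, we may assume that the given flag is $[v_0]$, with $v_0\in V\otimes E_0\otimes\CO(S)$ nonzero on each fiber. Given $E$, choose a nonzero $a\in R$ with $aE_0\cap E=0$. Then
$$
(v,\tau)\mapsto(1-\tau)v+\tau av_0
$$
is an $\bbA^1$-homotopy over $S$ from the inclusion $S\times_\CZ Y_E\to S\times_\CZ Y_{E+aE_0}$ to a map that factors through the section $av_0$. So a cofinal sequence of the objects $\bH(S\times_\CZ Y_E)$ is interleaved with the constant sequence $\bH(S)$.
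\end{proof}

\sssec{}\label{sssec:real}
Let $k=\bbC$, and let $\Lambda\to T(\bbC)$ be a continuous semialgebraic map from a point or an interval. Put $Y_{E,\Lambda}=Y_E(\bbC)\times_{T(\bbC)}\Lambda$, and let $Y_\Lambda$ be the homotopy colimit of these spaces over $E\subseteq R$. Define $Y(\CU)_\Lambda$ likewise. The lemma applies to the left Kan extension of $S\mapsto S(\bbC)\times_{T(\bbC)}\Lambda$. Thus $Y(\CU)_\Lambda$ does not depend on $R$, and for $\Lambda=\{t\}$ it is $|\CZ_{\nabla_t}(\CU_t)|$.

\section{Local models}\label{sec:models}

Here $k$ is arbitrary and $\nabla$ is a family of connections over $T$. We make precise the assertion that the complement of $\CZ(\CU)$ has infinite codimension.

\ssec{Statement and proof}

\begin{prop}\label{prop:models}
There is a chain of open subsets $\CU=\CU_0\subseteq\dots\subseteq\CU_N=J^\ell$ with the following property. Fix $j$, a subspace $E$, a $k$-point $y$ of $Y_E(\CU_{j+1})\setminus Y_E(\CU_j)$ and an integer $n\geq0$. Then there exist
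\begin{itemize}
\item an open neighbourhood $S$ of $y$ in $Y_E(\CU_{j+1})$ and an integer $c\geq0$;
\item a smooth map $Q\to S\times\bbA^{c+n}$ and a closed subscheme $M\subseteq Q$ defined by $c$ equations;
\item a section $S\to M$ and a $T$-morphism $M\to Y_K(\CU_{j+1})$ whose composite is the inclusion,
\end{itemize}
such that every point of $M$ that is not mapped to $Y_K(\CU_j)$ lies over $S\times\{0\}$.
\end{prop}

\begin{proof}
We will shrink $S$, $Q$ and $M$ around $y$ and its image without further comment.

\step{1}
Let $I_0$ be the ideal of $J^\ell\setminus\CU$, and put $I_{j+1}=I_j+\CD^\ell(I_j)$. This chain stabilizes. By Section \ref{sssec:bracket}, its last term is preserved by all vector fields relative to $T$. It is nonzero on each fiber of $J^\ell\to T$, and these fibers are smooth and irreducible. Hence it is the unit ideal. Define $\CU_j$ to be the complement of the zero set of $I_j$.

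Let $\bar f$ be the flag corresponding to $y$, and write $L=L_{\bar f}$. By assumption, there is a section $P$ of $I_j$ near the generic point of $j^\ell\bar f$, which vanishes along $j^\ell\bar f$ and whose differential there is nonzero on $\CD^\ell$. This differential kills the tangent line to $j^\ell\bar f$, so it is nonzero on the vertical part of $\CD^\ell$. Let $P'$ be the linearization of $f\mapsto P(j^\ell f)$ at $\bar f$.

\step{2}
We claim that there is a differential operator $\Psi:K\to\fg_K/\fb_{\bar f}$ such that
\begin{equation}\label{eqn:Psi}
L\Psi=0,\qquad P'\Psi\neq0.
\end{equation}
Write $u=(u',u'')$, with $u'\in\fh_{\bar f}/\fb_{\bar f}$ and $u''$ in a complement. The equation $Lu=0$ expresses $\partial u''$ linearly in terms of $u'$ and $u''$. So the $K[\partial]$-module $\mathcal M$ defined by this equation has a $K$-basis formed by the components of $u'',u',\partial u',\partial^2u',\dots$

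The vertical part of $\CD^\ell$ corresponds to the coordinates $\partial^\ell u'$. Thus $P'$ is a combination of $u'',u',\dots,\partial^\ell u'$ in which $\partial^\ell u'$ does occur. The elements $\partial^iP'$ are therefore linearly independent, that is, $P'$ is not torsion in $\mathcal M$. Since $\mathcal M$ is the sum of a free module and a torsion module, some homomorphism $\mathcal M\to K[\partial]$ does not kill $P'$. This is the claim.

\step{3}
Take $S$ affine. Let $v$ be the tautological vector over $S$, and let $g$ be a frame of $[v]$. Choose a relative effective Cartier divisor $D\subseteq X\times S$ outside of which $g$, $A$ and $v$ are regular and $v$ is nowhere zero. Choose $x\in X(k)$ with $x\times S$ disjoint from $D$, and a coordinate $z$ at $x$.

On the formal disc at $x$, there is a flat frame $g\Gamma$ with $\Gamma(x)=1$. Factor $\Gamma=bn_0^{-1}$, with $b$ valued in $B$ and $n_0$ in $N^-$. In the frame $gb$, the connection is $d+\varphi$, where $\varphi=n_0^{-1}dn_0$ is regular and $\fn^-$-valued.

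Let $\delta$ denote a local equation of $D$, and fix $e$ such that $\delta^e\Ad(g)$ is regular along $D$. For $m\geq1$, let $F_m$ be the $B$-bundle on $X\times S$ glued from the frames
$$
g\ \text{ away from } D\cup x,\qquad g\,\rhoch(\delta)^{-e}\ \text{ near } D,\qquad g\,b\,\rhoch(z)^m\ \text{ at } x.
$$
On the induced $G$-bundle, the poles of $\nabla$ are bounded by $e'D+x$, with $e'$ independent of $m$. Indeed, the connection form at $x$ is $m\rhoch\,dz/z+\Ad(\rhoch(z)^{-m})\varphi$, and the second term is regular.

\step{4}
On the fiber $X\times y$, consider the vector bundles
$$
\mathcal A_m=(\fg/\fb)_{F_m},\qquad \mathcal B_m=(\fg/\fh)_{F_m}\otimes\Omega_X(e'D+x).
$$
They are successive extensions of line bundles whose degrees tend to infinity with $m$. So their $H^1$ vanish for all $m\geq m_0$, for some $m_0\geq 1$. The operator $L$ induces maps $L_m:H^0(\mathcal A_m)\to H^0(\mathcal B_m)$. We claim that
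$$
\dim\coker L_m\leq c:=\dim\coker L_{m_0}\qquad(m\geq m_0).
$$
By the snake lemma, it is enough to see that $L:\mathcal A_m/\mathcal A_{m_0}\to\mathcal B_m/\mathcal B_{m_0}$ is onto. In the frame $gb$, we have $Lu=du+[\varphi,u]$ modulo $\fh$, which is triangular with respect to height. For a root $\alpha$ of height $i$ with $\fg^{-\alpha}\not\subseteq\fh$, the diagonal entry is
$$
d:z^{-mi}k[[z]]/z^{-m_0i}k[[z]]\longrightarrow z^{-mi-1}k[[z]]dz/z^{-m_0i-1}k[[z]]dz.
$$
This map is bijective, and the claim follows.

\step{5}
Consider the $S$-scheme of $B$-reductions of the $G$-bundle induced by $F_m$. It has a section, given by $F_m$. Since $H^1(\mathcal A_m)=0$, it is smooth over $S$ on an affine neighbourhood $Q'$ of the image of $y$, with relative tangent space $H^0(\mathcal A_m)$ there. Since $H^1(\mathcal B_m)=0$, the $\fh$-flag condition is the vanishing of a section of a vector bundle on $Q'$, whose relative differential at our point is $L_m$. Let $M$ be its zero locus.

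Choose $\operatorname{rank}L_m$ of these equations with independent relative differentials. They define $Q\subseteq Q'$, smooth over $S$ with relative tangent space $\ker L_m$. By Step 4, $M$ is defined in $Q$ by at most $c$ equations.

Let us lift the map $M\to\CZ$ to $Y_K$. Let $X'$ be the complement in $X$ of $x$ and of the poles of $E$. Away from $D$, the universal reduction gives a line subbundle of $V\otimes\CO$ on $X'\times M$. Near $D$, this line is spanned by $gn_1g^{-1}v$, where $n_1$ takes values in $N^-$, equals $1$ over the section $S$, and has logarithm divisible by $\delta^e$. By the choice of $e$, this vector is regular along $D$. Using it as a local generator, we get a line bundle on $X'\times M$ with a map to $V\otimes\CO$.

Over $X'\times S$, this line bundle is generated by $v$. As $X'\times M$ is affine, $v$ extends to a global section. This is the required map $M\to Y_K$, and it lands in $Y_K(\CU_{j+1})$ by openness.

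\step{6}
Precomposing $\Psi$ with multiplication by a suitable nonzero function, we may assume that it sends $\CO(X\setminus x)$ into $\bigcup_mH^0(\mathcal A_m)$, hence into $\bigcup_m\ker L_m$. By \eqref{eqn:Psi}, the kernel of $P'\Psi$ is finite-dimensional. We can thus fix $m$ so large that $P'$ has rank at least $c+n$ on $\ker L_m$.

The Taylor coefficients of $P(j^\ell f)$ at a general point of $X$ are regular functions on $M$. They vanish at each point that is not mapped to $Y_K(\CU_j)$. Their relative differentials at our point are the Taylor coefficients of $P'(u)$, for $u\in\ker L_m$. So $c+n$ of them have independent relative differentials. Extending these functions to $Q$ gives the smooth map $Q\to S\times\bbA^{c+n}$.
\end{proof}

\section{Removing the open condition}\label{sec:reduction}

We now show that the inclusion $\CZ(\CU)\subseteq\CZ$ is detected neither by homotopy groups nor by D-modules pulled back from $T$. In particular, genuine opers are reduced to extended ones.

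\ssec{Two topological lemmas}

\sssec{}
The first lemma is a version with real parameters of the connectivity theorem for links due to Milnor \cite{Mi} and Hamm \cite{Ha}, and the proof follows theirs. For the standard facts of semialgebraic geometry, see \cite{BCR}.

\begin{lem}\label{lem:link}
Let $\Lambda\subseteq\bbR^p$ be locally closed and semialgebraic. Let $\Phi(a,u)$ be a Nash map from an open subset of $\bbR^p\times\bbC^{c+n}$ to $\bbC^c$, holomorphic in $u$, with $n\geq1$. Put
$$
M=\{(a,u):a\in\Lambda,\ \Phi(a,u)=0\},
$$
and let $M'\subseteq M$ be a closed semialgebraic subset on which $u=0$. Then $W\setminus M'\to W$ is $(n-1)$-connected for every open $W\subseteq M$.
\end{lem}

\begin{proof}
Choose a Whitney stratification of $(M,M')$ and remove the strata of $M'$ in order of increasing dimension. Each stratum has a neighbourhood that is a fiber bundle over it, with fiber the cone on its link \cite[Part I, Chapter 1]{GM}. It therefore suffices to show that the links are $(n-2)$-connected.

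As the stratum lies in $\bbR^p\times0$, we can use a normal slice of the form (affine subspace of $\bbR^p$)$\times\bbC^{c+n}$. After renaming, we must prove that $M\cap\bbS$ is $(n-2)$-connected, where $\bbS$ is a small sphere centered at $0\in M$.

Near $0$, the set $\Lambda$ is the zero set of a semialgebraic $C^2$ function $\chi\geq0$, see \cite{DM}. Put $\psi=|\Phi|^2+\chi(a)$. At a critical point $s$ of $\psi|_{\bbS}$ with $\psi(s)>0$, we have $\operatorname{grad}\psi=\mu s$ for some real $\mu$. If $\bbS$ is small, then $\mu>0$. Otherwise, the curve selection lemma would give an arc issuing from $0$ along which $\psi$ is positive and nonincreasing, whereas $\psi(0)=0$.

The complex subspace $0\times\ker\partial_u\Phi(s)$ has dimension at least $n$. It is killed by $d\psi$, so it is tangent to $\bbS$. On this subspace, the Hessian of $\psi|_{\bbS}$ is
$$
w\mapsto2\operatorname{Re}\langle\partial_u^2\Phi(w,w),\Phi\rangle-\mu|w|^2.
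$$
The real part of a complex quadratic form is nonpositive on a real subspace of half dimension. Hence the Hessian has at least $n$ negative eigenvalues.

This property persists under a $C^2$-small perturbation of $\psi$ to a Morse function on $\{\psi\geq\epsilon\}$. So $\bbS$ is obtained from $\{\psi\leq\epsilon\}$ by attaching cells of dimension at least $n$. For $\epsilon$ small, $\{\psi\leq\epsilon\}$ deformation retracts onto $M\cap\bbS$. Since $\dim\bbS\geq2n-1$, we are done.
\end{proof}

\sssec{}
The second lemma adapts an argument of Eilenberg and Wilder \cite{EW} to filtered unions.

\begin{lem}\label{lem:local-global}
Let $Y$ be the homotopy colimit of a filtered system of locally compact semialgebraic sets $Y_E$ along closed embeddings. Let $Y^\circ$ be given by a system of open subsets $Y_E^\circ$, compatible under intersection. Assume that, for each $n$, $E$ and $y\in Y_E\setminus Y_E^\circ$, the inclusion of some neighbourhood of $y$ into some $Y_{E'}$ factors through a locally contractible space $M$ with the following property: for every open $W\subseteq M$, the inclusion $W^\circ\to W$ of the preimage of $Y^\circ$ is $n$-connected. Then $Y^\circ\to Y$ is a weak equivalence.
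\end{lem}

\begin{proof}
The assumption holds trivially at points of $Y_E^\circ$ as well. Let $F$ be a map from the closed $n$-disc to $Y_{E_0}$ that sends the boundary into $Y^\circ$. Its image $\Xi$ is compact. So we can choose $E_0\subseteq\dots\subseteq E_{n+1}$ such that the assumption holds near every point of $\Xi$ with $(E,E')=(E_i,E_{i+1})$. Fix a metric on $Y_{E_{n+1}}$.

By compactness, for each $\epsilon>0$ there is $\epsilon'>0$ with the following property. For $0\leq i\leq n$, any map $\bbS^{i-1}\to Y^\circ_{E_i}$ within distance $\epsilon'$ of a point of $\Xi$ extends to a map from the $i$-disc to $Y^\circ_{E_{i+1}}$ within distance $\epsilon$ of that point.

Triangulate the $n$-disc finely and proceed by induction on the skeleta. We obtain a map $F'$ to $Y^\circ_{E_{n+1}}$ that equals $F$ on the boundary and is as close to $F$ as we wish. Since $Y_{E_{n+1}}$ is a Euclidean neighbourhood retract, $F'$ is homotopic to $F$ relative to the boundary.
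\end{proof}

\begin{cor}\label{cor:negligible}
In the situation of Section \ref{sssec:real}, the map $Y(\CU)_\Lambda\to Y_\Lambda$ is a weak equivalence.
\end{cor}

\begin{proof}
Take $R=K$ and treat each inclusion $\CU_j\subseteq\CU_{j+1}$ of Proposition \ref{prop:models} separately. Locally, $Q$ is \'etale over $S\times\bbA^d\times\bbA^{c+n}$ for some $d$. This \'etale map and the equations of $M$ extend locally over an affine space containing $S$. So $M(\bbC)\times_{T(\bbC)}\Lambda$ is locally of the form considered in Lemma \ref{lem:link}, the parameter set being $(S(\bbC)\times_{T(\bbC)}\Lambda)\times\bbC^d$. As $n$ is arbitrary, Lemma \ref{lem:local-global} applies.
\end{proof}

\begin{cor}\label{cor:trivial}
Theorem A$'$ holds for the trivial connection $d$.
\end{cor}

\begin{proof}
By the previous corollary, we may choose $\CU$. Let it be the big cell in $J^0$. Then $\CZ_d(\CU)(S)$ consists of those $n\in N^-(K_S)$ for which $n^{-1}dn$ is $\fh$-valued. Conjugation by $\rhoch(\tau)^{-1}$ preserves this condition, and it extends to $\tau=0$ as the constant map $1$.
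\end{proof}

\ssec{Deducing Theorem B}

\sssec{}
Let $k$ be arbitrary. Full faithfulness can be tested on affine schemes mapping to the base, and \'etale locally on those. By Section \ref{sssec:families}, Theorem B therefore follows from the next statement. We prove it assuming Theorem A$'$; it is not used before Section \ref{sec:O}.

\begin{thm}\label{thm:families}
For any family of connections over an affine scheme $T$, the $!$-pullback $\Dmod(T)\to\Dmod(\CZ(\CU))$ is fully faithful.
\end{thm}

\begin{proof}
We first treat $\CZ$, and then remove the complement of $\CZ(\CU)$.

\step{1}
A geometric fiber of $Y_R\to T$, with $R\neq K$, is defined over a countable field, which embeds in $\bbC$. De Rham homology commutes with field extensions. So Theorem A$'$ and Lemma \ref{lem:model} show that all field-valued fibers of $\CZ\to T$ are homologically contractible.

This map is pseudo-proper, since $\GMaps(X,G/B)$ is so \cite{Ba}. For a pseudo-proper map with homologically contractible field-valued fibers, the $!$-pullback is fully faithful \cite[Lemma 6.1.7]{AG}. This settles the case $\CU=J^\ell$.

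\step{2}
For $\CF,\CF'\in\Dmod(T)$ and $p:\CY\to T$, let $\bH(\CY)$ be the complex $\Hom(p^!\CF,p^!\CF')$. Lemma \ref{lem:model} applies to $\bH$, viewed as a functor to the opposite category of complexes. It thus remains to show that $\bH(Y_K(\CU_{j+1}))\to\bH(Y_K(\CU_j))$ is an isomorphism.

We use the perverse t-structure. Taking colimits in $\CF$, we may assume that $\CF$ is coherent. By left completeness and the finite amplitude of pullbacks between schemes, we may assume that $\CF'$ is bounded below.

For a scheme $W$ over $Y_K(\CU_{j+1})$, let $W^\circ$ be the preimage of $Y_K(\CU_j)$ and $i$ the embedding of its complement. The fiber of $\bH(W)\to\bH(W^\circ)$ is
$$
\CE(W)=\Hom(p^!\CF,i_*i^!p^!\CF').
$$
This is a Zariski sheaf of complexes, and we must show that $\lim_E\CE(Y_E(\CU_{j+1}))=0$.

\step{3}
Fix $E$. Choose $a$ such that, on $Y_E$, the pullback of $\CF$ lies in degrees $\leq a$ and that of $\CF'$ in degrees $\geq-a$. Take $S,Q,M$ as in Proposition \ref{prop:models}, and let $d$ be the relative dimension of $Q$ over $S$.

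Since $M$ is defined by $c$ equations, the pullback of $\CF$ to $M$ lies in degrees $\leq a-d+c$. The complement of $M^\circ$ is closed in the fiber of $Q$ over $S\times\{0\}$, which is smooth over $S$ of relative dimension $d-c-n$. So $i^!p^!\CF'$ lies in degrees $\geq-a-d+c+n$. Hence $\CE(W)$ lies in degrees $\geq n-2a$ for every open $W\subseteq M$.

Now fix an integer $q$. By quasi-compactness, there is $E'\supseteq E$ such that restriction from $Y_{E'}(\CU_{j+1})$ to $Y_E(\CU_{j+1})$ is zero on the cohomology sheaves of $\CE$ in degrees $\leq q$. Repeat this $\dim Y_E+1$ times, and use the hypercohomology spectral sequence on $Y_E(\CU_{j+1})$. We obtain $E''$ such that
$$
\CE(Y_{E''}(\CU_{j+1}))\longrightarrow\CE(Y_E(\CU_{j+1}))
$$
is zero on cohomology in all degrees $\leq q$. As $E$ and $q$ are arbitrary, the limit vanishes.
\end{proof}

\section{Mild deformations}\label{sec:mild}

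In this section and the next, $k=\bbC$. For $x\in X$, we denote by $z$ a local coordinate at $x$ and put $K_x=\bbC((z))$.

\ssec{Cyclic flags}

\sssec{}
Call an $\fh$-flag $[v]$ \emph{cyclic} if $v,\nabla_\partial v,\dots,\nabla_\partial^{\ell}v$ generically span $V$, where $\ell=\dim V-1$. This condition is given by an open subset $\CU^{\mathrm{cyc}}\subseteq J^\ell$.

\begin{lem}\label{lem:cyclic}
\textup{(i)} The set $\CU^{\mathrm{cyc}}$ surjects onto $T$.

\textup{(ii)} If $f$ is cyclic, then $L_f$ becomes a coordinate projection with kernel $K^r$ after composition on both sides with invertible matrices over $K[\partial]$.
\end{lem}

\begin{proof}
(i) In a local flat frame, it suffices to find a holomorphic $\fh$-flag for $d$ that spans $V$, since its Wronskian is then nonzero. Let $e_1,e_2,\dots$ be negative simple root vectors, and solve
$$
n^{-1}dn=\sum_i e_i\frac{dz}{z-i},\qquad n(0)=1.
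$$
The monodromy group is Zariski dense in the abelianization of $N^-$, hence in $N^-$. Let $v_+$ be a highest weight vector. The span of the vectors $n(z)v_+$ is stable under monodromy and contains $v_+$, so it is $V$.

(ii) Diagonalize $L_f$. If some diagonal entry is not a unit, the adjoint of $L_f$ has a nonzero formal solution at a general point of $X$. Via the Killing form, this is a flat section $\lambda$ of $\fg$ orthogonal to $\fh_f$. In particular, $\lambda$ lies in the nilradical of $\fb_f$, so $\lambda v=0$. By flatness, $\lambda$ kills every $\nabla_\partial^iv$, hence all of $V$. As $V$ is faithful, this is a contradiction.
\end{proof}

\ssec{The extension property}

\sssec{}\label{sssec:determinacy}
Let $\sigma=d+A$ and $x\in X$. The operator $\sigma:\fg((z))\to\fg((z))dz$ has finite-dimensional kernel and is an open map. Indeed, diagonalization reduces this to the case of a nonzero scalar operator. Such an operator sends $z^i$ to $P(i)z^{i+e}$ plus higher terms, for some integer $e$ and some nonzero polynomial $P$.

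So there are $a,N_x\geq0$ such that $\sigma$ is injective on $z^a\fg[[z]]$ and the image of this space contains $z^{N_x}\fg[[z]]dz$. Denote the resulting right inverse by
$$
\iota:z^{N_x}\fg[[z]]dz\longrightarrow z^a\fg[[z]].
$$
We take $N_x=0$ where $A$ is regular and $N_x\geq1$ at its poles, and put $D_\sigma=\sum_xN_x\cdot x$.

\begin{defn}
The family $\nabla_t=\sigma+t\eta$, with $t\in\bbA^1$ and $\eta\in\fg\otimes\Omega_K$, is \emph{mild} if $\eta$ vanishes along the divisor $D_\sigma$ and all its poles are simple, with nilpotent residues.
\end{defn}

\begin{prop}\label{prop:extension}
Consider a mild family. Let $S=Y_E(\CU^{\mathrm{cyc}})$, with structure map $\tau:S\to\bbA^1$, and let $y\in S$ satisfy $\tau(y)=0$. Then, for some $E'\supseteq E$, there is a holomorphic map germ
$$
(S\times\bbA^1,(y,0))\longrightarrow Y_{E'}
$$
that sends $(s,t)$ into the fiber over $t$ and sends $(s,\tau(s))$ to $s$.
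\end{prop}

\begin{cor}\label{cor:mild}
For a mild family, $Y_{(0,1]}\to Y_{[0,1]}$ is a weak equivalence.
\end{cor}

\begin{proof}
By Corollary \ref{cor:negligible}, we may restrict to cyclic flags. Let $y$ lie over $0$. By the proposition, the inclusion of a small neighbourhood $W$ of $y$ factors through $M=W\times[0,\epsilon)$, and the preimage of $Y_{(0,1]}$ in $M$ is $W\times(0,\epsilon)$. So Lemma \ref{lem:local-global} applies.
\end{proof}

\ssec{Proof of Proposition \ref{prop:extension}}

\sssec{}
Let $(C,\fm)$ be the completed local ring of $S\times\bbA^1$ at $(y,0)$, and put $I=(t-\tau)\subseteq C$. The tautological vector $v\in V\otimes E\otimes C$ defines an $\fh$-flag $f$ for $\nabla_\tau$. A bar denotes reduction modulo $\fm$, and we write $L=L_{\bar f}$.

It suffices to find $v_1\in V\otimes E'\otimes C$, for some finite-dimensional $E'$, such that $v+(t-\tau)v_1$ defines an $\fh$-flag for $\nabla_t$. Indeed, this is a finite system of polynomial equations in $v_1$ with convergent coefficients. By Artin's theorem \cite{Art}, such a system has a convergent solution as soon as it has a formal one.

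\sssec{}
If $\eta$ has no pole, we declare some point outside $D_\sigma$ to be a pole with residue zero. Choose a finite set $\Sigma\subseteq X$ containing the poles of $\sigma$, $\eta$ and $E$, and the zeros of $\bar v$. Enlarge it so that the normal form of Lemma \ref{lem:cyclic}(ii) is valid on $U=X\setminus\Sigma$. Then $L$ is surjective over $\CO(U)$ and over each $K_x$. Its kernels are compatibly identified with $\CO(U)^r$ and, homeomorphically, with $K_x^r$.

\sssec{}\label{sssec:properties}
Let $(C',\fm')$ range over the Artinian local $C$-algebras with residue field $\bbC$. Let $\mathsf{Def}_U(C')$ be the set of $\fh$-flags for $\nabla_t$ on $U\times\Spec C'$ that reduce to $\bar f$. Define $\mathsf{Def}^\circ_x(C')$ in the same way over $C'((z))$. Since $L$ is surjective, these functors are \emph{smooth}: the lifts of a point along a small extension form a nonempty torsor under the tangent space. Their tangent spaces are $\CO(U)^r$ and $K_x^r$.

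For each $x\in\Sigma$, we will construct a smooth functor $\mathsf{Def}_x$. Each of its $C'$-points determines an element $h_x\in G(C'((z)))$, equal to $1$ modulo $\fm'$, such that $h_x^{-1}\nabla_th_x-\nabla_\tau$ is $\fh_f$-valued. By Section \ref{sssec:gauge}, the flag $h_xf$ defines a map $\mathsf{Def}_x\to\mathsf{Def}_x^\circ$. The following will hold.
\begin{itemize}
\item[(a)] If $IC'=0$, there is a distinguished point, and it has $h_x=1$.
\item[(b)] The pole order of $h_x$ in the representation $V$ is bounded, independently of $C'$ and of the point.
\item[(c)] The image $\Theta_x\subseteq K_x^r$ of the tangent space of $\mathsf{Def}_x$ is open.
\item[(d)] If $x$ is a pole of $\eta$, the construction depends on a large integer $m$, and the subspaces $\Theta_x$ increase with $m$ and exhaust $K_x^r$.
\end{itemize}

\sssec{}
Suppose first that $x$ is not a pole of $\eta$. For $w\in z^{N_x}\fg[[z]]dz\otimes\fm'$, we have
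$$
\exp(\iota w)^{-1}\,\sigma\,\exp(\iota w)=\sigma+\sum_{i\geq0}\frac{(-\ad\iota w)^i}{(i+1)!}\,w.
$$
The sum is a bijective function of $w$, being the identity plus terms of higher order. Hence each $\zeta\in z^{N_x}\fg[[z]]dz\otimes\fm'$ functorially determines $h(\zeta)\in G(C'[[z]])$ with $h(\zeta)^{-1}\sigma h(\zeta)=\sigma+\zeta$.

Clearing denominators, choose elements $X_i\in\fg\otimes C[[z]]$ of $\fh_f$ whose reductions form a basis of $\fh_{\bar f}$ over $K_x$. Let $\mathsf{Def}_x(C')$ be the set of tuples $\psi_i\in z^{N_x}\fm'[[z]]dz$, and put
$$
h_x=h(t\eta)^{-1}\,h\Big(\tau\eta+\sum_i\psi_iX_i\Big).
$$
This makes sense because $\eta$ vanishes along $D_\sigma$. We have $h_x^{-1}\nabla_th_x=\nabla_\tau+\sum\psi_iX_i$. Smoothness, (a) and (b) are clear.

For (c), lift a $z$-adically small element of $\ker L$ to a small $u\in\fg((z))$. Then $\sigma u=\sum\psi_i\bar X_i$ with the $\psi_i$ small, and $u=\iota(\sigma u)$. So the class of $u$ belongs to $\Theta_x$.

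\sssec{}
Suppose now that $x$ is a pole of $\eta$, with residue $\xi$. The connection $\sigma$ is regular at $x$. Since $\xi$ is nilpotent, the operators $i+t\ad\xi$ are invertible for all integers $i\geq1$. Solving order by order, we find $\Gamma(t)\in G(\bbC[t][[z]])$ such that
$$
\Gamma(t)^{-1}\nabla_t\Gamma(t)=d+t\xi\,dz/z.
$$
Choose a maximal unipotent subgroup $N'$ with $\xi\in\fn'$. The complement of its open orbit in $G/B$ is a hyperplane section in $\bbP V$. As $\bar f$ is cyclic and $\Gamma(0)$ is a flat frame for $\sigma$, the flag $\Gamma(0)^{-1}\bar f$ is not contained in that hyperplane.

Thus $f'=\Gamma(\tau)^{-1}f$ lies in the open orbit, after inverting an element of $C[[z]]$ that is nonzero modulo $\fm$. There we have $\fg=\fn'\oplus\fb_{f'}$. Clearing denominators, choose elements $X_1,\dots,X_r\in\fn'\otimes C[[z]]$ of $\fh_{f'}$ whose reductions form a basis of $\fn'\cap\fh_{\bar f'}$ over $K_x$.

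Let $\mathsf{Def}_x(C')$ be the set of pairs $(u,\psi)$, with $u\in N'(C'((z)))$ equal to $1$ modulo $\fm'$ and $\psi_i\in z^{-m}\fm'[[z]]dz$, such that
\begin{equation}\label{eqn:local}
u^{-1}\Big(d+t\xi\frac{dz}z\Big)u=d+\tau\xi\frac{dz}z+\sum_i\psi_iX_i.
\end{equation}
Put $h_x=\Gamma(t)\,u\,\Gamma(\tau)^{-1}$. Property (a) is clear. The linearization of \eqref{eqn:local} is
$$
(w,\psi)\mapsto dw-\sum_i\psi_i\bar X_i\in\fn'((z))dz.
$$
In our frame, $L$ sends $w\in\fn'((z))$ to the class of $dw$ modulo the $\bar X_i$. Since $L$ is surjective and $d$ has finite-dimensional cokernel, the linearization is surjective for $m$ large. So $\mathsf{Def}_x$ is smooth. Moreover,
$$
\Theta_x=\Big\{w:dw\in\sum_iz^{-m}\bbC[[z]]\bar X_i\,dz\Big\},
$$
which gives (c) and (d).

For (b), choose a basis of $V$ in which $\fn'$ is strictly triangular. Equation \eqref{eqn:local} expresses the derivative of each entry of $u$ through entries closer to the diagonal, with coefficients having poles of order at most $m$. By induction, the poles of $u$ have order at most $m\dim V$.

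\sssec{}
Consider the fiber product
$$
\mathsf{Def}=\mathsf{Def}_U\times_{\prod_{x\in\Sigma}\mathsf{Def}_x^\circ}\prod_{x\in\Sigma}\mathsf{Def}_x.
$$
The obstruction to lifting one of its points along a small extension lies in the cokernel of
$$
\CO(U)^r\oplus\bigoplus_{x\in\Sigma}\Theta_x\longrightarrow\bigoplus_{x\in\Sigma}K_x^r.
$$
By (c), this cokernel is a quotient of $H^1(X,\CO(-N\Sigma))^r$ for some $N$. It is therefore finite-dimensional, and it is spanned by the image of $K_x^r$ for any single $x\in\Sigma$. By (d), it vanishes for $m$ large. Fix such an $m$.

Put $C_i=C/\fm^i$. By (a), the flag $f$ gives compatible points of $\mathsf{Def}(C_i/I)$. All our functors commute with fiber products of rings. Lifting successively along the surjections
$$
C_{i+1}\longrightarrow C_i\times_{C_i/I}C_{i+1}/I,
$$
we extend these points to compatible points of $\mathsf{Def}(C_i)$.

\sssec{}
Each of these points gives a line subbundle of $V\otimes\CO$ on $U\times\Spec C_i$, together with generators $h_xv$ on the punctured discs. These data define a line bundle $\CL_i$ on $X\times\Spec C_i$. By (b), it maps to $V\otimes\CO(N_1\Sigma)$, with $N_1$ independent of $i$. Modulo $I$, it is the trivial bundle and the map is $v$.

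Choose $N_2\geq 0$ with $H^1(X,\CO(N_2\Sigma))=0$. Then $\lim_iH^0(\CL_i(N_2\Sigma))$ is a finite free $C$-module, whose reduction modulo $I$ is $H^0(X,\CO(N_2\Sigma))\otimes C/I$. Lift the section $1$ to it. The image of this lift lies in $V\otimes E'\otimes C$, with $E'=H^0(X,\CO((N_1+N_2)\Sigma))$. It is congruent to $v$ modulo $I$. It satisfies the equations of $Y_{E'}$ over $t$, since it does so modulo each $\fm^i$. This proves the proposition. \qed

\section{Proof of the main theorem}\label{sec:main}

By Corollary \ref{cor:negligible}, it is enough to prove that $\CZ_\sigma$ is contractible. We fix $R\neq K$ and let $E$ run through an increasing sequence of subspaces that exhausts $R$.

\ssec{Generic segments}

\sssec{}\label{sssec:proper}
Let $T$ be a Zariski open subset of a vector space, carrying a family of connections. The space $Y_E(\bbC)$ is the product of $\bbR_{>0}$ and its subset of unit vectors, and the latter is semialgebraic and proper over $T$. By triangulation, we get two facts.
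\begin{itemize}
\item[(P1)] For $\Lambda\subseteq T$ compact and semialgebraic, the preimage of some neighbourhood of $\Lambda$ in $Y_E$ retracts onto the preimage of $\Lambda$.
\item[(P2)] Let $W$ be a neighbourhood of $t\in T$. For $t'$ close enough to $t$, the fiber $Y_{E,t'}$ can be deformed into $Y_{E,t}$ within the preimage of $W$.
\end{itemize}

\sssec{}
By \cite[Corollaire 5.1]{Ve}, the map $Y_E\to T$ is a topological fiber bundle over a dense Zariski open subset $T^E$. Put $T^\infty=\bigcap_ET^E$. A straight segment $\gamma:[0,1]\to T$ is \emph{generic} if it maps $(0,1]$ into $T^\infty$. The complement of $T^\infty$ is a countable union of sets of real codimension at least two. So, for any $t\in T$, the segment from $t$ to almost every point is generic.

Pull our family back along a generic segment. For $0<\epsilon\leq1$, the inclusions
\begin{equation}\label{eqn:segment}
Y_{E,0}\hookrightarrow Y_{E,[0,\epsilon]},\qquad Y_{E,\epsilon}\hookrightarrow Y_{E,(0,1]}
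\end{equation}
are then homotopy equivalences. For the second, this holds because the family is trivial over $(0,1]$. For the first, it holds for small $\epsilon$ by properness and triangulation, and then for all $\epsilon$ by the same triviality.

\ssec{Standard families}

\sssec{}\label{sssec:standard}
Fix a basis $(\xi_j)$ of $\fg$ consisting of nilpotent elements. Given $\sigma$ and a very ample line bundle $\CL$, let $T(\sigma,\CL)$ be the variety of tuples $(p,q)=(p_j,q_j)_j$ with
$$
p_j\in H^0(X,\Omega_X\otimes\CL(-D_\sigma)),\qquad q_j\in H^0(X,\CL)\setminus0.
$$
It carries the family of connections
$$
\nabla_{p,q}=\sigma+\sum_j\frac{p_j}{q_j}\,\xi_j.
$$
Over the connected subvariety $\Delta=\{p=0\}$, this family is constant and equal to $\sigma$.

For $q$ general, the zeros of the $q_j$ are simple, pairwise distinct and disjoint from $D_\sigma$. The family $t\mapsto\nabla_{tp,q}$ is then mild. Also, for almost every $(p,q)$, the segment $t\mapsto(tp,q)$ is generic. For a segment with both properties, Corollary \ref{cor:mild} and \eqref{eqn:segment} give weak equivalences
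\begin{equation}\label{eqn:both}
Y_0\xrightarrow{\ \simeq\ }Y_{[0,1]}\xleftarrow{\ \simeq\ }Y_1.
\end{equation}

\begin{prop}\label{prop:general}
Let $T=T(d,\CL)$ be based at the trivial connection. Then $Y_t$ is contractible for every $t\in T^\infty$.
\end{prop}

\begin{proof}
By \eqref{eqn:both} and Corollary \ref{cor:trivial}, this holds for one point of $T^\infty$. Any two points of $T^\infty$ are joined by a path in $T^\infty$, and along such a path every $Y_E$ is a fiber bundle.
\end{proof}

\sssec{}
In the next proposition, the arc may start at any point of $\Delta$, including those where the $q_j$ vanish on $D_\sigma$.

\begin{prop}\label{prop:move}
Let $\gamma':[0,1]\to T(\sigma,\CL)$ be a polynomial arc with $\gamma'(0)\in\Delta$, and pull the standard family back along it. Let $\alpha:\bbS^n\to Y_{E_0,0}$ be a map. Then there are $E\supseteq E_0$, a number $\epsilon>0$, a retraction $\theta:Y_{E,[0,\epsilon]}\to Y_{E,0}$ and a map $\beta:\bbS^n\to Y_{E,\epsilon}$ such that $\theta\beta$ is homotopic to $\alpha$.
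\end{prop}

\begin{proof}
We work over $T=T(\sigma,\CL)$, and write $Y_E^\sigma$ for the common fiber of $Y_E$ over the points of $\Delta$. Choose a segment $\gamma_0$ that starts in $\Delta$ and is both generic and mild, as in Section \ref{sssec:standard}. View $\alpha$ as a map to the fiber over $\gamma_0(0)$.

By \eqref{eqn:both}, there is $E\supseteq E_0$ such that $\alpha$ is homotopic, in the part of $Y_E$ over $\gamma_0$, to a map to the fiber over $\gamma_0(1)$. Fix this $E$. Since $Y_E$ is trivial over $\gamma_0((0,1])$, the same is true with $[0,1]$ replaced by $[0,\epsilon]$, for any $\epsilon\in(0,1]$.

Join $\gamma_0(0)$ to $\gamma'(0)$ by a polygonal path $\Lambda\subseteq\Delta$. Its preimage in $Y_E$ is $\Lambda\times Y_E^\sigma$. By (P1), the projection to $Y_E^\sigma$ extends to a continuous map $\theta$ on the preimage of a connected open neighbourhood $W$ of $\Lambda$. Call $t\in W$ \emph{good} if $\alpha$ is homotopic to $\theta\beta$ for some $\beta:\bbS^n\to Y_{E,t}$.

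By the above, $\gamma_0(\epsilon)$ is good for small $\epsilon>0$. The set $W\cap T^E$ is connected, being the complement of a proper algebraic subset in $W$, and $Y_E$ is a fiber bundle over it. So all its points are good. It is dense in $W$, so all points of $W$ are good by (P2). It remains to choose $\epsilon$ such that $\gamma'([0,\epsilon])\subseteq W$.
\end{proof}

\ssec{End of the proof of Theorem A$'$}

\sssec{}
Let $\sigma=d+A$ be arbitrary. Take $\CL=\CO(D)$, where $D$ is a very ample effective divisor bounding the poles of $A$. Then $\sigma$ occurs in the family $T(d,\CL)$. Choose a generic segment $\gamma(t)=(p(t),q(t))$ in $T(d,\CL)$ that starts at $\sigma$.

Let $s$ be the canonical section of $\CO(D_\sigma)$, and set
$$
p_j'(t)=\big(p_j(t)q_j(0)-p_j(0)q_j(t)\big)s,\qquad q_j'(t)=q_j(t)q_j(0)s.
$$
For $\deg D$ large, the bundle $\CL'=\CL^{\otimes2}(D_\sigma)$ is very ample. Then $\gamma'=(p',q')$ is a polynomial arc in $T(\sigma,\CL')$ that starts in $\Delta$. The arcs $\gamma$ and $\gamma'$ define the same connection for each $t$. Hence they define the same spaces $Y_{E,[0,\epsilon]}$.

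\sssec{}
By \eqref{eqn:segment}, the map $Y_0\to Y_{[0,1]}$ is a weak equivalence. By Proposition \ref{prop:general}, the fibers $Y_\epsilon$ with $\epsilon>0$ are contractible. In particular, $Y_0$ is nonempty.

Let $\alpha:\bbS^n\to Y_0$ be any map, with $n\geq0$, and take $E,\epsilon,\theta,\beta$ as in Proposition \ref{prop:move}. By \eqref{eqn:segment}, the retraction $\theta$ is a homotopy inverse of the inclusion of $Y_{E,0}$. So $\alpha$ is homotopic to $\beta$ in $Y_{[0,1]}$. But $\beta$ factors through the contractible space $Y_\epsilon$. Thus $\alpha$ is null-homotopic in $Y_{[0,1]}$, and therefore in $Y_0=|\CZ_\sigma|$. This proves Theorem A$'$, and with it Theorems A and B. \qed

\section{Coherent cohomology}\label{sec:O}

We conclude by proving Theorem C, over an arbitrary $k$. As in \cite[Section 5.6]{BKS}, the point is to compare a space of generic maps with its de Rham prestack.

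\setcounter{subsection}{1}
\setcounter{subsubsection}{0}

\sssec{}
Put $\CY=\Opgen_{G,\sigma}$, so that $r$ is the rank of $G$. Let $\mathfrak F$ be the formal completion of $\GMaps(X,\bbP^r)$ at a constant map. Thus $\mathfrak F(S)=\mathcal N_S^{\oplus r}$, where $\mathcal N_S$ is the nilradical of $K_S$. It is shown in \cite[Section 5.6]{BKS} that $\Gamma^{\mathrm{IndCoh}}(\mathfrak F,\omega)\simeq k$. As $\mathfrak F$ is pseudo-proper, for $S$ affine we obtain
\begin{equation}\label{eqn:formal}
H^*(S\times\mathfrak F,\CO)\simeq\Hom\big(\Gamma^{\mathrm{IndCoh}}(\mathfrak F,\omega),\CO(S)\big)\simeq\CO(S).
\end{equation}

\begin{lem}
For any map $S\to\CY_{\dR}$, there is, Zariski locally on $S$, an isomorphism $S\times_{\CY_{\dR}}\CY\simeq S\times\mathfrak F$ over $S$.
\end{lem}

\begin{proof}
We are given a generic oper structure over $S_{\mathrm{red}}$. Locally, it has a frame in which $\nabla_\partial=\partial+e+b$, where $e$ is a fixed sum of negative simple root vectors and $b$ is $\fb$-valued. Lift this frame to $g\in G(K_S)$. For $S'\to S$, the flags over $S'$ that extend the given one over $S'_{\mathrm{red}}$ are the $g\exp(w)B$ with $w\in\fn^-\otimes\mathcal N_{S'}$.

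Let $\kappa:\fn^-\to k^r$ be a graded projection onto $\ker(\ad e)$. Send $w$ to the pair formed by $\kappa(w)$ and the connection form in the frame $g\exp(w)$, taken modulo $\fg^{\geq-1}$. The linearization of this map is
$$
w\mapsto\big(\kappa(w),\ \partial w+[e+b,w]\bmod\fg^{\geq-1}\big).
$$
It is triangular for the principal grading, and its diagonal part $(\kappa,\ad e)$ is invertible. By induction on the powers of $\mathcal N_{S'}$, our map is a bijection onto $(k^r\oplus\fg/\fg^{\geq-1})\otimes\mathcal N_{S'}$. The oper structures correspond to $k^r\otimes\mathcal N_{S'}$.
\end{proof}

\sssec{}
Take the limit of \eqref{eqn:formal} over all $S\to\CY_{\dR}$, using the lemma and Zariski descent. This gives $H^*(\CY,\CO)\simeq H^*(\CY_{\dR},\CO)$. The right-hand side is the de Rham cohomology of $\CY$, which equals $k$ by Theorem \ref{thm:families}. \qed

\begin{thebibliography}{GLC5}

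\bibitem[AG]{AG} D. Arinkin and D. Gaitsgory, \emph{The category of singularities as a crystal and global Springer fibers}, J. Amer. Math. Soc. 31 (2018).

\bibitem[Ar]{Ar} D. Arinkin, \emph{Irreducible connections admit generic oper structures}, arXiv:1602.08989.

\bibitem[Art]{Art} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).

\bibitem[Ba]{Ba} J. Barlev, \emph{D-modules on spaces of rational maps}, Compos. Math. 150 (2014).

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[Be]{Be} D. Beraldo, \emph{Stability for holomorphic spheres in rationally connected varieties}, arXiv:2612.51002.

\bibitem[BKS]{BKS} D. Beraldo, D. Kazhdan and T. M. Schlank, \emph{Contractibility of the space of generic opers for classical groups}, arXiv:1801.00655.

\bibitem[DM]{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

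\bibitem[DS]{DS} V. Drinfeld and C. Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. 2 (1995).

\bibitem[EW]{EW} S. Eilenberg and R. L. Wilder, \emph{Uniform local connectedness and contractibility}, Amer. J. Math. 64 (1942).

\bibitem[FL]{FL} F. Forstneri\v{c} and F. L\'arusson, \emph{The Oka principle for holomorphic Legendrian curves in $\bbC^{2n+1}$}, arXiv:1611.01780.

\bibitem[FZ]{FZ} E. Frenkel and X. Zhu, \emph{Any flat bundle on a punctured disc has an oper structure}, Math. Res. Lett. 17 (2010).

\bibitem[Ga]{Ga} D. Gaitsgory, \emph{Contractibility of the space of rational maps}, Invent. Math. 191 (2013).

\bibitem[GLC4]{GLC4} D. Arinkin, D. Beraldo, L. Chen, J. F\ae rgeman, D. Gaitsgory, K. Lin, S. Raskin and N. Rozenblyum, \emph{Proof of the geometric Langlands conjecture IV: ambidexterity}, arXiv:2409.08670.

\bibitem[GLC5]{GLC5} D. Gaitsgory and S. Raskin, \emph{Proof of the geometric Langlands conjecture V: the multiplicity one theorem}, arXiv:2409.09856.

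\bibitem[GM]{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[Gr]{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Ha]{Ha} H. Hamm, \emph{Lokale topologische Eigenschaften komplexer R\"aume}, Math. Ann. 191 (1971).

\bibitem[Ka]{Ka} R. Kashyap, \emph{Global existence of difference oper structures for reductive groups}, arXiv:2612.19676.

\bibitem[Mi]{Mi} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, 1968.

\bibitem[PS]{PS} \'A. del Pino and T. Shin, \emph{Microflexibility and local integrability of horizontal curves}, arXiv:2009.14518.

\bibitem[Ve]{Ve} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\end{thebibliography}

\end{document}
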